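# Scaling with running exponents near random criticality in two-dimensional lattice Dirac fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Morita and Hatsugai proposed, from numerical data, a scaling law with fitted power laws for the $\pi$-flux model with random hopping. We prove a scaling law for this lattice model when the hopping variance $s$ is small, for lengths up to $\exp(c/s)$. With probability tending to one, the low-lying levels approach those of clean Dirac fermions once the energy is multiplied by $Z=\exp(2u+u^2/2)$, where $u=(s/\pi)\ln L$. This determines the density of states, the scaling length and the Thouless number. The exponents drift with the scale, and the Thouless number has no anomalous dimension at order $s$. The proof shows that the one-loop Gade–Wegner flow, so far a field-theoretical prediction, is exact in this limit.

---

Disorder can localize a quantum particle [1], and the scaling theory [2] predicts that in two dimensions it generically does so at every energy. Bipartite lattices with random hopping are an exception. Gade and Wegner argued that their sublattice symmetry keeps the band center critical and makes the density of states singular there [3]. Random Dirac fermions provide a weak-coupling approach to such critical points [4].

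A lattice realization is the random hopping (RH) model with flux $\pi$ per plaquette [5]. Morita and Hatsugai studied it on squares of side $L\le 50$ [6]. They assumed that the Thouless number depends only on $L/\xi(E)$. For their disorder strength they fitted $\xi\sim|E|^{-0.75}$, a density of states $\sim|E|^{0.39}$, and an Ohm's law in dimension $d^*\simeq1.8$. In this paper we derive the scaling form, and the functions that replace these fits, from the lattice Hamiltonian at weak disorder.

After multiplication of the wavefunctions by $i^{x_1+x_2}$, the RH model on $\mathbb Z^2$ reads

$$
H(x,x+e_\nu)=-H(x+e_\nu,x)=i\eta_\nu(x)\,(1+W\zeta_{x,\nu}),\qquad \eta_1=(-1)^{x_2},\quad \eta_2=1. \tag{1}
$$

The $\zeta$'s are independent, with a fixed symmetric nondegenerate law on $[-1,1]$. Put $s=W^2\,\mathbb E\zeta^2$. The uniform law of Ref. [6] has $s=W^2/3$. We write $H=D+V$, where $D$ is the clean Hamiltonian.

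A kernel $A$ that is invariant under $2\mathbb Z^2$ has a $4\times4$ symbol, defined by $A(e^{ik\cdot x}\varphi)=e^{ik\cdot x}\hat A(k)\varphi$ for 2-periodic $\varphi$. Let the Pauli matrices $\sigma$ and $\sigma'$ act on the parities of $x_1$ and $x_2$. Then

$$
\hat D(k)=-2(\Gamma_1\sin k_1+\Gamma_2\sin k_2),\qquad \Gamma_1=\sigma_1\sigma_3',\quad\Gamma_2=\sigma_1'.
$$

For a torus of side $L\in4\mathbb N$ we extend the disorder periodically. We denote by $H_\theta$ the restriction of $H$ to functions with $\psi(x+Le_\nu)=e^{i\theta_\nu}\psi(x)$.

We recall what is known beyond Ref. [6]. In the continuum description the disorder becomes a vector potential and a mass, with variances $g_A$ and $g_M$. Guruswamy, LeClair and Ludwig found by supersymmetry that $g_M$ does not flow while $g_A$ grows linearly in $\ln L$ [7]. The one-loop equations also appear in Ref. [8]. At extremely small energies the density of states is predicted to diverge as $|E|^{-1}\exp(-c|\ln|E||^{2/3})$ [9,10], and an upturn has been seen numerically [11].

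These arguments take the continuum limit for granted and do not control rare configurations. The closest rigorous work we know concerns other marginal problems at weak coupling. These are the four-dimensional Anderson model [12,13] and heat equations with critical random initial data [14]. The flow equations (14) below are those of Refs. [7,8]. What is new is the proof that they govern the spectrum of (1), and the limit laws that follow.

We begin with the density of states. Let $N(E)$ be the integrated density of states per site of the infinite system, measured from the band center. Put

$$
Z(u)=e^{2u+u^2/2},\qquad \varepsilon=|\ln W|^{-1/2}.
$$

**Theorem 1.** *There is $\tau>0$ such that, as $W\to0$, uniformly for $e^{-\tau/W^2}\le E\le W^2$,*

$$
N(E)=\frac{E^2}{8\pi}\,e^{4u+u^2}\,\bigl(1+O(\varepsilon)\bigr),\qquad u=\frac s\pi\ln\frac1E. \tag{2}
$$

We turn to finite-size scaling. Let $0\le E_1(\theta)\le E_2(\theta)\le\cdots$ be the upper half of the spectrum of $H_\theta$. Let $y_1(\theta)\le y_2(\theta)\le\cdots$ list the numbers $|2\pi q+\theta|$, $q\in\mathbb Z^2$, each twice.

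**Theorem 2.** *Let $W\to0$ with $W^{-2}\le L\le e^{\tau/W^2}$, and put $u=(s/\pi)\ln L$.*

*(i) For each fixed $k$, with probability $1-O(W)$,*

$$
\tfrac12LZ(u)\,E_k(\theta)=y_k(\theta)+O(\varepsilon)\qquad\text{for all }\theta. \tag{3}
$$

*(ii) If $u$ converges, then each of the following converges in law:*

$$
\frac{LZ(u)}{2\sqrt s}E_1(0)\Rightarrow|R_A-R_M|,\qquad \frac{LZ(u)}{2\sqrt s}E_2(0)\Rightarrow R_A+R_M .
$$

*Here $R_A$ and $R_M$ are the lengths of independent centered Gaussian vectors in $\mathbb R^2$, with covariances $(1+u)\mathbb 1$ and $\mathbb 1$ respectively.*

The proofs use a flow, of the type introduced by Polchinski [15], that smooths the potential and conserves the number of negative eigenvalues. The operator $D^2$ is the Laplacian with step two. Define

$$
P_t=e^{-tD^2},\qquad G_t=2\int_0^tDP_{2t'}\,dt',\qquad \Phi_t(A)=P_tA(1+G_tA)^{-1}P_t .
$$

Let $A$ be Hermitian with $\|G_{t'}A\|<1$ for $t'\le t$. Then $A_t=\Phi_t(A)$ satisfies

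$$
\partial_tA_t=-(D+A_t)DA_t-A_tD(D+A_t).
$$

Hence $\Phi_{t'}\circ\Phi_t=\Phi_{t+t'}$. Moreover $D+A_t=M_t^\dagger(D+A)M_t$, where $\partial_tM_t=-M_tDA_t$ and $M_0=1$. By Sylvester's law of inertia, $D+A_t$ and $D+A$ have equally many negative eigenvalues in each sector $\theta$.

For $\ell\ge1$, $\ell^2/2\le t\le2\ell^2$ and $r\le2$, the standard lattice heat-kernel bounds give

$$
|\nabla^rP_t(x,y)|\le C\ell^{-2-r}e^{-2|x-y|/\ell},\qquad |G_t(x,y)|\le \frac{C\,e^{-2|x-y|/\ell}}{1+|x-y|}, \tag{4}
$$

where $\nabla$ is a difference with step two.

Fix $E\in[e^{-2\tau/W^2},W]$ and $W^{-1}\le L\le W^{-5}/E$. Let $\ell_j=2^j$, and let $J$ be the largest integer with $\ell_J\le\min(W/E,\,W^{1/4}L)$. Call an entry $(x,y)$ *odd* or *even* according to the parity of $x_1+x_2-y_1-y_2$. Its weight is

$$
\omega_j(x,y)=\ell_j^3\ \ \text{(odd)},\qquad \omega_j(x,y)=\ell_j^2\,W/E\ \ \text{(even)}.
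$$

For $j\le J$ the even weight is the larger one. It keeps track of the energy term with relative precision.

Let $A$ be an $L$-periodic random kernel. Let $A^S$ be its value after the bonds in a periodic set $S$ are resampled. With $\|\cdot\|_p$ the $L^p$ norm over the disorder, set

$$
\begin{aligned}
\|A\|_{j,p}&=\sup_{x,y}\ \omega_j\,e^{|x-y|/\ell_j}\|A(x,y)\|_p,\\
[A]_{j,p}&=\|A\|_{j,p}+\sup_{x,y,S}\ \omega_j\,e^{\mathrm{dist}(x,S)/\ell_j}\|A(x,y)-A^S(x,y)\|_p .
\end{aligned}
$$

We omit $p$ for nonrandom kernels. A bound holds *with margin* if it stays true when the exponents in the norm on its left side are multiplied by $3/2$.

**Lemma 1.** *Let $j<J$, $P=P_{3\ell_j^2}$ and $G=G_{3\ell_j^2}$. Then, with margin,*

$$
[PA_1GA_2\cdots GA_kP]_{j+1,p}\le C^k\sum_r[A_r]_{j,p_r}\prod_{r'\ne r}\|A_{r'}\|_{j,p_{r'}} .
$$

*The exponents obey $\sum_{r'}1/p_{r'}=1/p$ and may be chosen separately for each $r$.*

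*Proof.* Use the weight $e^{3|x-y|/4\ell_j}$. The weighted row sums of $A_r$ are $O(\ell_j^{-1})$ times its norm, those of $G$ are $O(\ell_j)$, and those of $P$ are $O(1)$. Bound the last $P$ pointwise and apply Hölder's inequality.

For the resampled difference, change one factor at a time. The distance from $x$ to that factor, plus the distance from the factor to $S$, is at least $\mathrm{dist}(x,S)$.

Finally, $G$ is odd and $P$ is even. An even entry of the product therefore contains an even entry of some $A_r$, which supplies the even weight. ∎

The averaged kernels are constrained by symmetry. Each symmetry of the square lattice, combined with a gauge transformation by signs, commutes with $D$ and preserves the law of $V$. The signs are 2-periodic, because the bounded zero modes of $D$ are exactly the 2-periodic functions.

The two unit translations act on symbols by anticommuting matrices that commute with $\Gamma_1$ and $\Gamma_2$. An invariant symbol thus lies in the span of $1,\Gamma_1,\Gamma_2,\Gamma_1\Gamma_2$. The axial and diagonal reflections then force

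$$
\hat A(k)=a+\kappa\hat D(k)+O(k^2), \tag{5}
$$

with scalars $a$ and $\kappa$. They satisfy $|a|\le C(E/W)\|A\|_j$ and $|\kappa|\le C\|A\|_j$.

For $i\le j$ write $\mathcal P_{ij}A=P_tAP_t$ with $t=\ell_j^2-\ell_i^2$, and put $\lambda=\ell_j/\ell_i$.

**Lemma 2.** *Let $\lambda\ge2$ and $\ell_j\le L$.*

*(a) If $A$ is nonrandom and invariant, with $a=\kappa=0$, then $\|\mathcal P_{ij}A\|_j\le C\lambda^{-1}\|A\|_i$.*

*(b) Let $A$ be centered and $p$ even. Suppose $[A]_{i,2}\le v$ and $[A]_{i,q}\le wq$ for $2\le q\le p$, where $w\ge v$. Then, with margin,*

$$
[\mathcal P_{ij}A]_{j,p}\le C\left(v\sqrt p+\frac{w^3}{v^2}\,\frac p\lambda\right).
$$

*The even entries gain an additional factor $\lambda^{-1}$.*

*(c) A joint cumulant of entries $A_1(x_1,y_1),\dots,A_r(x_r,y_r)$, with $r\ge2$, is bounded by*

$$
C_r\,e^{-c_r\mathcal D/\ell_i}\prod_h[A_h]_{i,r}/\omega_i(x_h,y_h).
$$

*Here $\mathcal D$ is $\sum_h|x_h-y_h|$ plus the diameter of $\{x_h\}$ on the torus.*

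*Proof.* (a) We have $\mathcal P_{ij}A=AP_{2t}$, and the zeroth and first moments of $A$ vanish. Expanding $P_{2t}$ to second order gains $\lambda^{-2}$. The change of norm costs at most $\lambda$.

(b) Tile the torus by rectangles $\Delta$ with sides between $\ell_i$ and $2\ell_i$. Let $Y_\Delta$ collect the terms $P_t(x,x')A(x',y')P_t(y',y)$ with $x'\in\Delta$ modulo $L$. Write $Y_\Delta=\sum_{R\ge1}Y_{\Delta,R}$, using the increments of its conditional expectations given the bonds within distance $R\ell_i$ of $\Delta$. By (4) and the definition of the norm,

$$
\|Y_{\Delta,R}\|_q\le\omega_j^{-1}e^{-3|x-y|/2\ell_j}\,e^{-R/8}f_\Delta\,[A]_{i,q},\qquad \sum_\Delta f_\Delta^2\le C,\quad f_\Delta\le C/\lambda .
$$

For even entries $f_\Delta$ is smaller by a factor $\lambda^{-1}$, because $\omega_j/\omega_i=\lambda^2$.

For fixed $R$ the variables split into $O(R^2)$ families of independent ones. After removal of the prefactors, their $q$th moments are at most $q!\,f_\Delta^qv^2w_*^{q-2}$, where $w_*=e^3w^3/v^2$. Treat real and imaginary parts separately. Expanding the $p$th power of the sum over one family gives

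$$
\mathbb E\Bigl(\sum Y\Bigr)^p\le p!\,z^{-p}\exp\Bigl(2z^2v^2\sum f_\Delta^2\Bigr),\qquad 0<z\le(2w_*\max f_\Delta)^{-1}.
$$

This is Bernstein's argument, and it uses only moments up to order $p$. Optimize over $z$, then sum over the families and over $R$. The same argument applies to $A-A^S$, with $\mathrm{dist}(x,S)$ in place of $|x-y|$.

(c) Split the $x_h$ into two groups at mutual distance at least $1/r$ of the diameter. Independently resample the bonds far from each group. This makes the groups independent, so the cumulant vanishes. The error is bounded by the resampling part of the norm. A geometric mean with the direct bound adds the decay in $|x_h-y_h|$. ∎

We now define the effective potentials. Fix a small absolute constant $\delta$. Let $\Theta_j$ project each entry of a kernel onto the disc of radius $\delta e^{-|x-y|/\ell_j}/\omega_j$. This cutoff is a contraction and respects Hermiticity and the symmetries. With $P=P_{3\ell_j^2}$, set $U_0=V-E$ and

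$$
\begin{aligned}
U_{j+1}&=PU_jP+T_j,\qquad T_j=\Psi_j(\Theta_jU_j)-P(\Theta_jU_j)P,\\
\Psi_j(A)&=(1+\gamma_jP)\bigl(D+\Phi_{3\ell_j^2}(A)\bigr)(1+\gamma_jP)-D .
\end{aligned} \tag{6}
$$

By Lemma 1 the series for $\Phi$ converges. Write $U_j=\mu_j+X_j$ with $\mu_j=\mathbb EU_j$, and let $a_j,\kappa_j$ be the coefficients (5) of $\mu_j$.

The numbers $\gamma_j$ restore the Dirac velocity every $m=\lfloor1/\varepsilon\rfloor$ steps. We take $(1+\gamma_j)^2=(1+\kappa_{j+1-m})^{-1}$ if $m$ divides $j+1$, and $\gamma_j=0$ otherwise. As long as no cutoff has acted, $D+U_j$ is congruent to $H-E$.

The noise is measured on the four zero modes. For parities $o,o'\in\{0,1\}^2$, put

$$
\langle A\rangle_{oo'}=\frac2L\sum_{x\in[0,L)^2,\ x\equiv o}\ \sum_{y\equiv o'}A(x,y),\qquad Q_j=\mathbb E\,\langle X_j\rangle\otimes\langle X_j\rangle .
$$

Introduce the vector-potential and mass matrices

$$
\mathsf A_1=\sigma_3\sigma_2',\quad \mathsf A_2=\sigma_2,\quad \mathsf M_1=\sigma_2\sigma_3',\quad \mathsf M_2=\sigma_2',
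$$

and let $Q(g_A,g_M)=g_A\sum_\nu\mathsf A_\nu\otimes\mathsf A_\nu+g_M\sum_\nu\mathsf M_\nu\otimes\mathsf M_\nu$.

Of the eight bonds in a $2\times2$ cell, two couple to each of the matrices $\sigma_2(1\pm\sigma_3')/2$ and $(1\pm\sigma_3)\sigma_2'/2$. Hence $Q_0=Q(s,s)$.

**Proposition.** *There are constants $K_0,K,c,\tau>0$ and an even integer $p_0\ge c/W^2$ such that, for small $W$ and all $j\le J$,*

$$
[U_j]_{j,2}\le K_0W,\qquad [U_j]_{j,p}\le KW\sqrt p\quad(2\le p\le p_0). \tag{7}
$$

*Moreover, with $u_j=(s/\pi)\ln\ell_j$,*

$$
\kappa_j=O(W^2),\qquad a_j=-EZ(u_j)\bigl(1+O(\varepsilon)\bigr),\qquad Q_j=Q\bigl(s(1+u_j),s\bigr)+O(\varepsilon s). \tag{8}
$$

*With probability at least $1-e^{-c/W^2}$, no cutoff acts at any $j\le J$.*

*Proof.* Let $p_0$ be the largest even integer with $KW\sqrt{p_0}\le\delta/e$. We prove (7) by induction, together with

$$
|a_j|\le2E,\qquad|\kappa_j|\le W^{3/2},\qquad|Q_j|\le2|Q_0| . \tag{9}
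$$

These hold for $j=0$. Assume them for all indices below $j$. Constants written $C$ do not depend on $K_0$ or $K$. Constants in $O(\cdot)$ may depend on them and on the order of a fixed moment.

*Step 1: consequences of the hypothesis.* For $h<j$ and $2\le q\le p_0$, Lemma 1 gives

$$
[T_h-\mathbb ET_h]_{h+1,q}\le CK^2W^2q,\qquad\|\mathbb ET_h\|_{h+1}\le CW^{3/2}. \tag{10}
$$

To see this for $q\le p_0/2$, estimate two factors of each nonlinear term in $L^{2q}$ and the others by $\delta$. For larger $q$, estimate one factor in $L^q$ and use $\delta\le CKW\sqrt q$. The terms containing $\gamma_h$ are covered by (9).

Iterating (6) gives, for $i\le j$,

$$
X_j=\mathcal P_{ij}X_i+\sum_{h=i}^{j-1}\mathcal P_{h+1,j}(T_h-\mathbb ET_h). \tag{11}
$$

Take $i=0$. Since $V$ has no even entries, the extra gain in Lemma 2(b) makes the sum geometric for the even part. Thus, for fixed $p$,

$$
[X_h^{\rm even}]_{h,p}=O(W^2)\qquad(h\le j).
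$$

Next consider the third moments of $X_h$, measured with the weights and decay of Lemma 2(c). They vanish at $h=0$, because $\zeta$ is symmetric. Each step of (6) adds a source of size $O(W^4)$, by (10) and Lemma 2(c).

Propagation through a scale ratio $\lambda$ reduces such a source by $C/\lambda$. Indeed, its six points lie within $O(\ell_i)$ of each other, so the six heat kernels give

$$
\ell_j^{-12}\cdot\ell_j^2\ell_i^{10}\cdot\ell_i^{-9}=\ell_j^{-9}\lambda^{-1}.
$$

The third moments of $X_h$ are therefore $O(W^4)$, uniformly in $h$.

*Step 2: the flow.* Let $i$ be the largest multiple of $m$ below $j$, so that $\lambda=\ell_j/\ell_i\le2^m=W^{-o(1)}$. Drop the index $i$ on $U,\mu,X,\ell$. Let $P,G$ correspond to $t=\ell_j^2-\ell_i^2$. Set aside, for now, a possible factor $1+\gamma_{j-1}P$ in the last step.

A normalized entry $z$ is changed by the cutoff by at most $|z|^4/\delta^3$. This change is Lipschitz, and it vanishes for $|z|\le\delta$. So each step of (6) equals its cubic Taylor polynomial up to $O(W^4)$ in $[\cdot]_{h,p}$, for fixed $p$. Composing the steps order by order with Lemma 1 costs a constant factor per step. By the semigroup property,

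$$
U_j=P\,(U-UGU+UGUGU)\,P+\mathcal R,\qquad[\mathcal R]_{j,p}\le W^{4-o(1)}. \tag{12}
$$

We evaluate averages of (12) by expanding in cumulants. Three facts suffice.

1. $G$ annihilates 2-periodic functions, and averaged kernels preserve them. An averaged factor at either end of a chain therefore contributes nothing at zero momentum.

2. If a cumulant ties together both ends of a $G$, that $G$ contributes $O(\ell)$, uniformly in $\lambda$. This follows from (4) and Lemma 2(c). Periodic images are suppressed by $e^{-cW^{-1/4}}$, since $\ell_j\le W^{1/4}L$.

3. Regard $G(z)$ as a $4\times4$ matrix that depends on the displacement $z$ between cells. Then

$$
\sum_zG(z)\otimes G(z'\mp z)=\pm\frac{\ln\lambda}{4\pi}\sum_\nu\Gamma_\nu\otimes\Gamma_\nu+O\Bigl(1+\Bigl|\ln\frac{1+|z'|}{\ell}\Bigr|\Bigr).
$$

The last formula follows from Parseval's identity. In terms of the cell momentum $\mathbf p=2k$, the symbol of $G$ is $-\Gamma\cdot\mathbf p\,(1-e^{-2t\mathbf p^2})/\mathbf p^2+O(1)$. The logarithm comes from the range $1/\ell_j<|\mathbf p|<1/(1+|z'|)$. The error term averages to $O(1)$ against the kernels of range $\ell$ that occur below.

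For $\kappa$, the term $\mu G\mu$ contributes $2ta_i^2=O(E^2\ell_j^2)=O(W^2)$. The term $\mathbb E\,XGX$ contributes $O(W^2)$ by fact 2. Higher orders contribute $W^{3-o(1)}$.

For $a$, we need the even part at zero momentum. The even part of $\mathbb E\,XGX$ contains $X^{\rm even}$, so it contributes $O(EW^2)$. The other terms containing $X^{\rm even}$, and the remainder, contribute $EW^{3-o(1)}$. By fact 1, what is left is $\mathbb E\,XG\mu^{\rm even}GX$, which fact 3 evaluates.

For $Q$, fact 1 gives

$$
\langle U_j\rangle=\langle U\rangle-\langle XGX\rangle+\langle XG(\mu+X)GX\rangle+\langle\mathcal R\rangle .
$$

By Lemma 2(c), the standard deviation of $\langle A\rangle$ is at most $C[A]_{j,2}$. Terms of total order five or more in the covariance are thus $W^{5-o(1)}$.

Terms with one third moment of $X$, or with one fourth cumulant, are $O(W^4)$ by Step 1 and fact 2. In the covariance of $\langle X\rangle$ with $\langle XGXGX\rangle$, a pairing of adjacent factors in the chain vanishes by fact 1. Two kinds of pairing remain:

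- the direct and crossed pairings of two copies of $\langle XGX\rangle$;
- the pairing of the two outer factors of $\langle XGXGX\rangle$, with the middle factor paired to $\langle X\rangle$.

Fact 3 evaluates both. Diagonalize the covariance as $Q_i=\sum_rB_r\otimes B_r$ with Hermitian $B_r$, and put

$$
F_{rr'\nu}=i(B_r\Gamma_\nu B_{r'}-B_{r'}\Gamma_\nu B_r),\qquad\tilde B_r=\sum_{r',\nu}B_{r'}\Gamma_\nu B_r\Gamma_\nu B_{r'} .
$$

The result is

$$
\begin{aligned}
\kappa_j&=\kappa_i+O(W^2),\\
a_j&=a_i\Bigl(1+\frac{\ln\lambda}{8\pi}\sum_r\mathrm{tr}B_r^2\Bigr)+O(EW^2),\\
Q_j&=Q_i+\frac{\ln\lambda}{8\pi}\Bigl[\sum_{r,r',\nu}F_{rr'\nu}\otimes F_{rr'\nu}+2\sum_r(B_r\otimes\tilde B_r+\tilde B_r\otimes B_r)\Bigr]+O(W^4).
\end{aligned} \tag{13}
$$

If $m$ divides $j$, the factor set aside multiplies $1+\kappa_j$, $a_j$ and $\langle X_j\rangle$ by $(1+\kappa_i)^{-1}$. This resets $\kappa_j$ to $O(W^2)$, with no accumulation from earlier blocks. Its effect on $a_j$ and $Q_j$ lies within the errors of (13).

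Equation (13) is an Euler scheme for a polynomial differential equation in $Q$ and $a$. We compute the vector field at $Q(g_A,g_M)$.

The matrices $\mathsf M_\nu$ anticommute with both $\Gamma$'s and with each other, and commute with both $\mathsf A$'s. The matrix $\mathsf A_\nu$ commutes with $\Gamma_\nu$, and anticommutes with the other $\Gamma$ and the other $\mathsf A$. Up to order and square roots of the variances, the nonzero $F$'s are:

- $\pm2\mathsf A_\nu$, from $(\mathsf M_1,\mathsf M_2,\Gamma_\nu)$;
- $\pm2\mathsf M_{3-k}$, from $(\mathsf A_\nu,\mathsf M_k,\Gamma_\nu)$.

They contribute $Q(g_M^2/\pi,\ 2g_Ag_M/\pi)$.

Next, $\tilde B=0$ for a vector potential and $\tilde B=-4g_AB$ for a mass. These terms contribute $Q(0,-2g_Ag_M/\pi)$. The mass terms cancel, and we obtain

$$
\frac{dg_A}{d\ln\ell}=\frac{g_M^2}\pi,\qquad\frac{dg_M}{d\ln\ell}=0,\qquad\frac{d\ln|a|}{d\ln\ell}=\frac{g_A+g_M}\pi . \tag{14}
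$$

The solution is $g_A=s(1+u)$, $g_M=s$, $a=-EZ(u)$.

There are $O(\tau/mW^2)$ blocks of $m$ steps, and each has relative error $O(W^2)$. Gronwall's inequality gives (8) at index $j$. For small $\tau$ and $W$, (9) follows.

*Step 3: the moment bounds.* For an invariant kernel at scale $h$, let $A^\circ=A-(a+\kappa D)P_{2\ell_h^2}$. This subtraction commutes with $\mathcal P$. Lemma 2(a) and (10) give

$$
\|\mu_j^\circ\|_j\le C2^{-j}W+CW^{3/2}.
$$

Together with (9), this yields $\|\mu_j\|_j\le CW$.

For the fluctuation use (11) with $i=\max(0,\,j-\lceil2\log_2(1/W)\rceil)$. By (10) and Lemma 2(b), the sum in (11) has norm at most

$$
CK^2W^2\bigl(\sqrt p\,|\ln W|+p\bigr).
$$

For $p\le p_0$ this is at most $KW\sqrt p/4$, because $\delta$ is small. For $p=2$ it is $o(W)$.

If $i=0$, Hoeffding's inequality bounds the first term of (11) by $CW\sqrt p$. Otherwise $\lambda\ge W^{-2}$. Lemma 2(b) with $v=K_0W$ and $w=KW$ then bounds it by $CK_0W\sqrt p$, with margin.

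For $p=2$ we need a better constant. Consider the variance of an odd entry of $\mathcal P_{ij}X_i$. Lemma 2(c) confines the four points of the covariance to within $O(\ell_i)$ of each other. Freezing the heat kernels at one of these points costs a relative error $O(1/\lambda)$. The remaining sum of covariances is an entry of $Q_i$.

The variance is thus at most $C\ell_j^{-6}(|Q_i|+K^2W^2/\lambda)$. Even entries are negligible by Lemma 2(b). So $\omega_j\|\mathcal P_{ij}X_i(x,y)\|_2\le CW$, and the same holds for resampled differences. A geometric mean with the bound that has margin gives

$$
[\mathcal P_{ij}X_i]_{j,2}\le CK_0^{2/3}W .
$$

Choose $K_0$ large, and then $K/K_0$ large. This proves (7) at index $j$ and closes the induction.

*Step 4: the cutoff.* By (7) and Markov's inequality, a given entry is cut with probability at most $e^{-p_0}$. Suppose no cutoff has acted before step $j$. Then the margin in Lemma 1 shows that only entries with $|x-y|\le C\ell_j$ can be cut.

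Modulo periodicity there are at most $CL^4$ such entries. Since $L\le e^{3\tau/W^2}$, the total probability $C(J+1)L^4e^{-p_0}$ is below $e^{-c/W^2}$ when $\tau$ and $c$ are small. ∎

It remains to count eigenvalues. From now on we use the weight $\ell_j^3$ for all entries. This only weakens (7), and Lemma 2 remains valid apart from its extra gain for even entries.

Let $A$ be Hermitian, and let $\bar A$ be the periodization of $|A(x,y)|$. Then $\|A_\theta\|\le\|\bar A\|$ for every $\theta$. For even $p$, Hölder's inequality along closed paths gives

$$
\mathbb E\,\mathrm{tr}\,\bar A^p\le(L/\ell_j)^2\bigl(C\|A\|_{j,p}/\ell_j\bigr)^p .
$$

Take $p\simeq|\ln W|$ and $\ell'=2^m\ell_J$. By (7) and Lemma 2(b), with probability $1-O(W^{10})$,

$$
\|U_J\|\le W|\ln W|/\ell_J,\qquad\|\mathcal P_{J,J+m}X_J\|\le W|\ln W|/\ell'. \tag{15}
$$

We use the second bound only when $EL\ge W^{3/4}$. In that case $W/2E<\ell_J\le W/E$ and $\ell'\le L$.

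In this case apply $\Phi_t$ once more, with $t=\ell'^2-\ell_J^2$. It is well defined, since $\|G_tU_J\|\le W^{1-o(1)}$. By (15), (8) and Lemma 2(a),

$$
\|\Phi_t(U_J)-a_JP_{2\ell'^2}\|\le CW|\ln W|/\ell'\le\varepsilon E .
$$

The eigenvalues of $D+a_JP_{2\ell'^2}$ are $\epsilon+a_Je^{-2\ell'^2\epsilon^2}$, where $\epsilon$ runs over the eigenvalues of $D$. Also $E\ell'\le W^{1-o(1)}$.

Let $n_\theta(E)$ and $n^0_\theta(E)$ count the eigenvalues of $H_\theta$ and $D_\theta$ below $E$. By congruence, with probability $1-O(W^{10})$ and for all $\theta$,

$$
n^0_\theta\bigl((1-O(\varepsilon))ZE\bigr)\le n_\theta(E)\le n^0_\theta\bigl((1+O(\varepsilon))ZE\bigr). \tag{16}
$$

Here $Z=Z(u_J)$. In each application below, $u_J$ differs from the $u$ of the theorem by $O(W^2|\ln W|)$.

*Proof of Theorem 1.* Take $L\simeq W^{-4}/E$. For energies $E'$ comparable to $E$, the clean count is

$$
n^0_\theta(E')=\frac{L^2}2+\frac{E'^2L^2}{8\pi}\bigl(1+o(\varepsilon)\bigr).
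$$

To average (16) we must bound its exceptional event. If no cutoff has acted, then $\|U_J\|\le C/\ell_J$, and so

$$
|n_\theta(E)-L^2/2|\le C(L/\ell_J)^2\le CW^{-2}E^2L^2 .
$$

This is negligible after multiplication by $W^{10}$. A cutoff acts with probability at most $E^3$, provided $\tau$ is small. Thus (2) holds for the averaged count on the torus.

For a polynomial of degree less than $L/2$, the averaged trace per site on the torus equals that in infinite volume. A step function can be approximated within $E^3$, outside a window of width $\varepsilon E$, by a polynomial with values in $[0,1]$ on the spectrum. Truncating the Chebyshev series of an error function achieves this with degree $O(|\ln E|/\varepsilon E)\ll L$.

So $N(E)$ lies between the torus values at $E(1\pm2\varepsilon)$, up to $O(E^3)$. ∎

*Proof of Theorem 2.* For (i), apply (16) at the $O(1/\varepsilon)$ energies $E=2y/LZ$ with $y=\varepsilon,2\varepsilon,\dots$, up to $\max_\theta y_k(\theta)+1$. The clean levels satisfy $LE_k/2=y_k+O(L^{-2})$, and (3) follows.

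For (ii), take $E=2y\sqrt s/LZ$ with fixed $y>0$. Then $\ell_J\simeq W^{1/4}L$, and (15) gives $\|U_J\|\le W^{3/4-o(1)}/L$.

At $\theta=0$ the operator $D$ has a four-dimensional kernel, and its other eigenvalues have modulus at least $c/L$. The Schur complement of $D+U_J$ on the kernel is

$$
a_J+\frac2L\langle X_J\rangle+O(L\|U_J\|^2)=\frac{2\sqrt s}L\left(\frac{\langle X_J\rangle}{\sqrt s}-y+o(1)\right).
$$

By Lemma 2(c), the cumulants of $\langle X_J\rangle/\sqrt s$ of order $r\ge3$ are $O((\ell_J/L)^{r-2})$. By (8), this matrix therefore converges to a Gaussian with covariance $Q(1+u,1)$.

The vector-potential and mass parts of the limit commute, and their squares are $R_A^2$ and $R_M^2$. Their product is traceless, so the eigenvalues are $\pm R_A\pm R_M$, with all four sign choices. Counting those below $y$ gives the two distribution functions. ∎

We can now read off the scaling. Define

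$$
\xi(E)=\frac2{E}\exp\Bigl[-\frac{2s}\pi|\ln E|-\frac{s^2}{2\pi^2}\ln^2E\Bigr].
$$

Equation (3) says that the levels occur at universal values of $y=L/\xi(E)$. The mean level spacing associated with (2) is $4\pi/(L^2Z^2E)$. For $k\ge3$, the Thouless number of the $k$th level, defined by a periodic-to-antiperiodic shift, therefore converges in probability:

$$
g_k\longrightarrow\frac{y_k(0,0)}\pi\,\bigl|y_k(\pi,0)-y_k(0,0)\bigr| .
$$

The limit depends neither on $u$ nor on the law of the hopping. This establishes the scaling hypothesis of Ref. [6] in the present regime.

The power laws of Ref. [6] are replaced by running exponents. Write $\xi\sim E^\beta$ and $dN/dE\sim E^\alpha$. The local slopes of our limiting curves are

$$
\beta=-1+\frac s\pi(2+u),\qquad\alpha=1-\frac{2s}\pi(2+u).
$$

The terms in $u$ come from the growth of $g_A$. No fixed exponent reproduces (2) over the whole range of energies. Theorem 2(ii) shows the same growth directly in the two lowest levels.

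The value $W=1$ of Ref. [6] lies outside the theorems, so a comparison is only indicative. For $0.05\le E\le0.3$ the formulas give $\beta\simeq-0.76$ and $\alpha\simeq0.5$, against the fitted $-0.75$ and $0.39$.

Finally we consider the dimension $d^*$. An anomalous dimension of the critical state would multiply $g_k$ by $L^{d^*-2}$. If $2-d^*$ were of order $s$, as $1-\alpha$ and $1+\beta$ are, this factor would stay away from one at $\ln L=\tau/W^2$. No such factor occurs. In this sense $d^*=2+o(s)$.

These results concern weak disorder and a small constant $\tau$. They do not reach the predicted divergence of the density of states, which (14) places at $|\ln E|\sim s^{-2}$. Nor do they prove localization at nonzero energy. Going further would require control of the rare regions in which the cutoff of (6) acts.
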